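\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Resolvent bounds beyond the Stein--Tomas exponent]{Resolvent bounds for Schr\"odinger operators\\ beyond the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For real potentials in $L^p(\R^\nu)$ the limiting absorption principle holds at all positive energies if $p=(\nu+1)/2$, and examples of Ionescu--Jerison and Frank--Simon show that it can fail for every larger $p$. We prove that for bounded potentials and $p<(\nu+1)/2+1/\nu$ it fails only on a set of Hausdorff dimension less than one. This set carries the positive singular spectrum. Its dimension is $O(p-(\nu+1)/2)$, and this order is optimal. For $p>(\nu+2)/2$ we construct potentials for which the principle, in its translation invariant form, fails at every positive energy. In the plane the two ranges meet at $p=2$.
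\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the positive spectrum of
$$
H=-\Delta+V \qquad\text{in } L^2(\R^\nu),\quad \nu\geq2,
$$
when all that is known about the decay of $V$ is that $V\in L^p(\R^\nu)$. Our potentials are always real-valued and bounded. We call an energy $E>0$ \emph{regular} if there is a constant $C$ such that
\begin{equation}\label{eq:lap}
\left\|\one_B\,(H-E-i\epsilon)^{-1}\,\one_{B'}\right\|\leq C\,(\rho\rho')^{1/2}
\end{equation}
for all $0<\epsilon\leq1$ and all balls $B,B'$ of radii $\rho,\rho'\geq1$. This is the limiting absorption principle of Agmon and H\"ormander \cite{Ag,AH}. We ask for it uniformly in the centers of the balls, since $L^p$ has no distinguished origin. The set of positive energies that are not regular is denoted by $\Sigma(V)$. It carries the singular spectrum of $H$ in $(0,\infty)$.

The existing theory ends at the Stein--Tomas exponent, so we write
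$$
p=\frac{\nu+1}{2}+\kappa .
$$
For $\kappa\leq0$, uniform Sobolev inequalities \cite{KRS} and Carleman estimates give a complete picture. There are no positive eigenvalues \cite{IJ,KT}, the limiting absorption principle holds at all positive energies \cite{GS,IS}, and the eigenvalue bound proposed by Laptev and Safronov \cite{LS} for complex potentials is true \cite{F}. All three statements break down as soon as $\kappa>0$. Frank and Simon \cite{FS}, simplifying a construction of Ionescu and Jerison \cite{IJ}, found potentials of arbitrarily small $L^p$ norm with the eigenvalue $1$. B\"ogli and Cuenin \cite{BC} then disproved the Laptev--Safronov conjecture in the same range. (The parameter $\gamma$ of these papers is $1/2+\kappa$.) We know of no earlier result that restricts the singular spectrum of a general $V\in L^p(\R^\nu)$, $\nu\geq2$, for any $\kappa>0$.

In one dimension the threshold is $p=1$, and much is known beyond it. By the work of Christ and Kiselev \cite{CK}, Remling \cite{R1} and Deift and Killip \cite{DK}, slow decay does harm only at exceptional energies. For $|V(x)|\leq C(1+|x|)^{-\alpha}$ with $1/2<\alpha<1$, Remling \cite{R2} showed that the singular spectrum lives on a set of dimension at most $2(1-\alpha)$. The search for a theory of this kind in higher dimensions has centered on Simon's $L^2$ conjecture \cite{Si,D1}, which Becker and Yang \cite{BY} recently disproved.

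\medskip

We show that there is such a theory for $L^p$ potentials. Our results are these.
\begin{enumerate}
\item[(A)] If $0<\kappa<1/\nu$, then $\Sigma(V)$ has Hausdorff dimension at most
\begin{equation}\label{eq:beta}
\beta_0=\frac{6\kappa}{1+4\kappa}\quad\text{if }\nu=2,\qquad
\beta_0=\frac{(\nu-1)\kappa}{1-\kappa}\quad\text{if }\nu\geq3 .
\end{equation}
In both cases $\beta_0<1$ (Theorem \ref{main}).
\item[(B)] In the same range the positive singular spectrum is carried by a set of dimension at most $\beta_0$. If $V$ has one sign, then $-\Delta+\lambda V$ has no singular continuous spectrum for almost every $\lambda$ (Corollary \ref{sing}).
\item[(C)] If $\kappa>1/2$, there is a $V\in L^p$ with $\Sigma(V)=(0,\infty)$ (Theorem \ref{ring}).
\item[(D)] If $0<\kappa\leq1/2$, there is a $V\in L^p$ with $\dim\Sigma(V)\geq\kappa$ (Theorem \ref{tubes}).
\end{enumerate}
By (A) and (D), the largest possible dimension of $\Sigma(V)$ is of the exact order $\kappa$ in every dimension $\nu\geq2$. In the plane, (A) and (C) locate a second threshold: almost every energy is regular if $p<2$, and none need be if $p>2$.

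\medskip

The obstacle to (A) is that for $\kappa>0$ a potential can guide a wave along a thin tube, a mechanism that goes back to Yafaev \cite{Y}. Forward scattering is then strong at \emph{every} energy, and removing a small set of energies does not make the Birman--Schwinger operator small. We therefore do not expand in powers of $V$. Instead we start from a Morawetz identity, as Perthame and Vega \cite{PV} did. For real $V$ the potential enters it only through the `force'
\begin{equation}\label{eq:force}
\int_{\R^\nu}V\dv(b\,|u|^2)\,dx ,
\end{equation}
where $b$ is a slowly varying vector field. This quantity is insensitive to forward scattering.

The new step is a bound on \eqref{eq:force} for most energies. We use the equation once to write one factor $u$ as a superposition of spherical waves emitted by $V$. The force then becomes a derivative of the other factor tangential to a light cone. The classical energy inequality for the wave equation shows that these derivatives are almost orthogonal for different energies (Lemma \ref{sieve}). This replaces Plancherel's theorem in the one-dimensional arguments. The wave equation and averages over the energy were used before in this subject, for other classes of potentials, by Denisov \cite{D1,D2}.

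\medskip

The examples for (C) are wave guides bent into rings, and the trial functions are Gaussian beams in the spirit of \cite{Ra}. Those for (D) are assembled from the potentials of \cite{FS}.

\medskip

Some questions remain. We do not decide the range $1/\nu\leq\kappa\leq1/2$, which in the plane is the single exponent $p=2$. We expect the threshold to be $p=(\nu+2)/2$ in all dimensions. This exponent is conjugate to the one in Tao's bilinear restriction theorem \cite{T}, which we do not use. Also, (C) and (D) concern the bound \eqref{eq:lap}. We do not claim that these examples have singular continuous spectrum.

\section{Counterexamples}

Suppose that $E$ is regular and that $\psi\in H^2(\R^\nu)$ is supported in a ball of radius $\rho\geq1$. Applying \eqref{eq:lap} to $(H-E-i\epsilon)\psi$ and letting $\epsilon\to0$, we get
\begin{equation}\label{eq:quasi}
\|\psi\|_2\leq C\rho\,\|(H-E)\psi\|_2 .
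\end{equation}
Both of our examples violate this inequality. They are sums of compactly supported pieces, translated so as to lie in disjoint balls, and each trial function lives in one of these balls. Here and below, $\chi$ is a smooth radial function with $0\leq\chi\leq1$ that equals $1$ for $|x|\leq1$ and $0$ for $|x|\geq2$, and $\chi_L=\chi(\cdot/L)$.

\begin{theorem}\label{ring}
Let $\nu\geq2$ and $p>(\nu+2)/2$. There is a real $V\in L^p\cap L^\infty$, with both norms as small as we please, such that $\Sigma(V)=(0,\infty)$.
\end{theorem}

\begin{proof}
Write $x=(r\cos\theta,r\sin\theta,x'')$. Fix $n\in\N$, let $N$ be large, and put $R=N^3$ and $y=(r-R,x'')\in\R^{\nu-1}$. For $0\leq c\leq N^{-2}$ let
$$
W_c=(N^{-4}|y|^2-c)\,\one_{\{|y|\leq N\log N\}} .
$$
Then $\|W_c\|_\infty\leq N^{-2}\log^2N$ and $\|W_c\|_p^p\leq CN^{\nu+2-2p}(\log N)^C$. Both tend to zero as $N\to\infty$.

Let $m$ be an integer with $\omega=m/R\in[1/(2n),2n]$, and put
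$$
\phi(y)=\exp\left(-\frac{|y-\omega^2Ne_1|^2}{2N^2}\right),\qquad
\psi=e^{im\theta}\,\phi(y)\,\chi\left(\frac{2y}{N\log N}\right).
$$
The Gaussian satisfies
$$
\left(-\Delta_y+N^{-4}|y|^2+\omega^2-2\omega^2N^{-3}y_1\right)\phi=E_m\phi,\qquad
E_m=\omega^2+(\nu-1-\omega^4)N^{-2}.
$$
On $e^{im\theta}\phi$ the operator $-\Delta$ acts as $-\Delta_y-r^{-1}\partial_r+m^2r^{-2}$. On the support of $\psi$,
$$
m^2r^{-2}=\omega^2-2\omega^2N^{-3}y_1+O(N^{-4}\log^2N),\qquad r^{-1}\partial_r\phi=O(N^{-4}\log N)\,\phi ,
$$
with constants depending on $n$. The terms in which the cutoff is differentiated are smaller than any power of $1/N$. Hence
$$
\|(-\Delta+W_c-E_m+c)\psi\|_2\leq C_nN^{-4}\log^2N\,\|\psi\|_2 ,
$$
and $\psi$ is supported in a ball of radius $\rho=2N^3$.

For large $N$, consecutive numbers $E_m$ differ by at most $5n/R$, and they reach beyond both ends of $[n^{-2},n^2]$. Let $c$ run through the values $l/(nR)$ with $l=0,\ldots,5n^2$. Then every $E\in[n^{-2},n^2]$ is within $1/(nR)$ of some $E_m-c$, and the corresponding $\psi$ satisfies
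$$
\rho\,\|(-\Delta+W_c-E)\psi\|_2\leq 3n^{-1}\|\psi\|_2 .
$$
We take these $5n^2+1$ pieces for every $n$, with $N=N(n)$ so large that their norms are small and summable. Then \eqref{eq:quasi} fails for every $E>0$.
\end{proof}

\begin{theorem}\label{tubes}
Let $\nu\geq2$ and $0<\kappa\leq1/2$. There is a real $V\in L^p\cap L^\infty$ with $\dim\Sigma(V)\geq\kappa$.
\end{theorem}

\begin{proof}
Write $x=(x_1,x')$. By \cite[Theorem 2.1]{FS} and its proof, for $N\geq1$ the function
$$
\psi_N=\left(N^2+(2x_1-\sin2x_1)^2+|x'|^4\right)^{-\nu}\sin x_1
$$
solves $(-\Delta+U_N)\psi_N=\psi_N$ with a real potential satisfying $|U_N|\leq C(N+|x_1|+|x'|^2)^{-1}$. In particular $\|U_N\|_p^p\leq CN^{-\kappa}$. The formula for $\psi_N$ shows that its $H^1$ norm over $\{|x|\geq AN\}$ is at most $CA^{-1}\|\psi_N\|_2$. For large $A$ put $\rho=2AN$, $\psi=\chi_{AN}\psi_N$ and $W=U_N\one_{\{|x|\leq\rho\}}$. Then
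$$
\rho\,\|(-\Delta+W-E)\psi\|_2\leq C\left(A^{-1}+AN|E-1|\right)\|\psi\|_2 .
$$
Thus, for $k\in[1,2]$, the rescaled piece $k^2W(k\,\cdot)$ forces the constant in \eqref{eq:quasi} to be at least $cA$ whenever $|\sqrt E-k|\leq(A^2N)^{-1}$.

Let $M_n\subset[1,2]$ be Cantor sets whose Hausdorff and box dimensions equal $\kappa_n$, where $\kappa_n<\kappa$ and $\kappa_n\to\kappa$. Cover $M_n$ by $O((A^2N)^{\kappa_n})$ intervals of length $(A^2N)^{-1}$ and take one piece for each interval. The $p$-th powers of their norms add up to $O(A^{2\kappa_n}N^{\kappa_n-\kappa})$, which is less than $2^{-n-A}$ if $N=N(n,A)$ is large. Using all $n$ and all large integers $A$, we obtain $V\in L^p\cap L^\infty$ such that $k^2\in\Sigma(V)$ for all $k\in\bigcup_nM_n$.
\end{proof}

\section{Bounds at all energies}

From now on $0<\kappa<1/\nu$ and $V\in L^p\cap L^\infty$ is real. The wave number $k$ lies in a compact interval $J\subset(0,\infty)$, and
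$$
z=k^2+i\epsilon,\qquad 0<\epsilon\leq1 .
$$
The lengths $L,L',\ell$ run through $1,2,4,\ldots$. Implicit constants may depend on $V$, $J$ and the exponents, but not on $\epsilon$ or on these lengths. We put $q_0=2(\nu+1)/(\nu-1)$ and
$$
\|u\|_X^2=\sup_{a\in\R^\nu,\ \rho\geq1}\ \frac1\rho\int_{|x-a|<\rho}|u|^2\,dx .
$$
An \emph{atom} is a function $f$ supported in a ball of some radius $\rho\geq1$ with $\|f\|_2\leq\rho^{-1/2}$. The space $X_*$ consists of the sums $f=\sum c_nf_n$ of atoms, normed by the infimum of $\sum|c_n|$. Thus $\|f\|_2\leq\|f\|_{X_*}$ and $|\int f\overline u|\leq\|f\|_{X_*}\|u\|_X$. The bound \eqref{eq:lap} says that the resolvent is bounded from $X_*$ to $X$, uniformly in $\epsilon$.

An \emph{$L$-kernel} is a function of the form
$$
K(x)=e^{ik|x|}\alpha(x),\qquad \supp\alpha\subset\{L/2\leq|x|\leq2L\},\qquad |\partial^m\alpha|\lesssim_m L^{-\frac{\nu-1}2-|m|}.
$$
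Direct differentiation shows that if $K$ is an $L$-kernel, then so are $L(\Delta+k^2)K$ and the components of $\nabla K$.

Let $G$ be the convolution kernel of $(-\Delta-z)^{-1}$. We put
$$
G_1=\chi G,\qquad G_L=(\chi_L-\chi_{L/2})G\quad(L\geq2),\qquad
P_L=2\nabla\chi_L\cdot\nabla G+(\Delta\chi_L)G .
$$
The following standard facts are proved in the appendix.

\begin{lemma}\label{kernels}
There is a $c>0$ such that $e^{c\epsilon L}G_L$ (for $L\geq2$) and $LP_L$ are $L$-kernels. The norms $\|G_1\|_{p'}$, $\|G_1\|_{W^{1,1}}$ and $\|(1+|\xi|^2)\widehat{G_1}\|_\infty$ are bounded. Every $L$-kernel $K$ satisfies
\begin{align}
&\|K*f\|_X+\|K*f\|_{q_0}+L^{-1/2}\|K*f\|_2\lesssim\min\{L^{1/2}\|f\|_2,\|f\|_{X_*}\},\label{eq:k1}\\
&\|K*f\|_X\lesssim L\|f\|_X,\label{eq:k2}\\
&\|K*f\|_s\lesssim L^{1-\frac{\nu+1}{2}(\frac1r-\frac1s)}\|f\|_r
\quad\text{if } 1<r\leq2\leq s \text{ and } \tfrac{\nu-1}{\nu+1}\leq\tfrac{r'}{s}\leq\tfrac{\nu+1}{\nu-1},\label{eq:k3}\\
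&\|K*f\|_\infty\lesssim\min\{L/\rho,\rho/L\}^{1/2}\quad\text{if $f$ is an atom of radius $\rho$}.\label{eq:k4}
\end{align}
\end{lemma}

Let $u\in H^2(\R^\nu)$ solve
\begin{equation}\label{eq:eq}
(H-z)u=f\in X_*,\qquad\text{and put}\qquad \cN=\|u\|_X+\|f\|_{X_*}.
\end{equation}
We split $u$ according to the distance that the wave has travelled:
$$
u=\sum_Lu_L,\qquad u_L=G_L*(f-Vu),\qquad u^{(L)}=\sum_{L'>L}u_{L'} .
$$
The series converges in $H^2$ since $\epsilon>0$. From $(-\Delta-z)(\chi_LG)=\delta_0-P_L$ we get
\begin{equation}\label{eq:avg}
u^{(L)}=P_L*u .
\end{equation}
So $u^{(L)}$ is nearly a free wave on the scale $L$, however strong $V$ is. We measure this by
$$
[w]_L=\|w\|_X+\|\nabla w\|_X+L\|(\Delta+k^2)w\|_X+\|w\|_{W^{1,q}} ,
$$
where $q$ is as in the next proposition.

\begin{proposition}\label{strichartz}
If $q>4p/(\nu-1)$ is sufficiently close to $4p/(\nu-1)$, then every solution of \eqref{eq:eq} satisfies
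$$
\|\nabla u\|_X+\sum_L\|u_L\|_{W^{1,q}}+\sup_L\,[u^{(L)}]_L\lesssim\cN .
$$
\end{proposition}

\begin{proof}
The bound on $\nabla u$ is Caccioppoli's inequality. The $X$ norms in $[u^{(L)}]_L$ are controlled by \eqref{eq:avg} and \eqref{eq:k2}. It remains to bound $\sum\|u_L\|_{W^{1,q}}$. Since $0<\kappa<1/\nu$, we may assume that $q>q_0$ and that $H^1\subset L^q$.

We first choose exponents. For $0<\tau\leq1$ define $\theta$, $r$ and $s$ by
$$
\frac1\theta=\frac qp+\tau,\qquad \frac1r=\frac1p+\frac{1-\tau}2+\frac\tau q,\qquad \frac1q=\frac{1-\theta}{q_0}+\frac\theta s .
$$
We claim that for some $\tau$ we have $\theta<1$ and the conditions in \eqref{eq:k3} hold strictly. It suffices to check this at $q=4p/(\nu-1)$, where
$$
\frac1{r'}=\frac12-\frac{2-\tau(1+\kappa)}{2p},\qquad
\frac{\nu+1}{\nu-1}\,\frac1s=\frac12-\frac{\kappa}{2p}\left(\frac4{\nu-1}+\tau\right).
$$
The first quantity is smaller than the second exactly when
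$$
\tau<\tau_*=\frac{2-4\kappa/(\nu-1)}{1+2\kappa}.
$$
If $\tau_*>1$ we take $\tau=1$, and then $0<1/s<1/q_0<1/r'<1/2$. Otherwise $\nu\leq3$ and $0<\tau_*\leq1$. At $\tau=\tau_*$ both quantities equal $\frac12-\frac{2\kappa}{(\nu-1)(1+2\kappa)}\in(0,\frac12)$, and we take $\tau$ slightly smaller than $\tau_*$. In either case $\theta<1$.

Interpolating between \eqref{eq:k1} and \eqref{eq:k4} for each atom, and using Sobolev's inequality for $L=1$, we find
\begin{equation}\label{eq:freeq}
\sum_L\|G_L*f\|_{W^{1,q}}\lesssim\|f\|_{X_*}.
\end{equation}
Now let $L\geq2$ and $v_L=G_L*(Vu)$. Let $Q$ be a cube of side $L$ and $\widetilde Q$ its $2L$-neighborhood. By \eqref{eq:avg} we have $v_L=G_L*f-(P_{L/2}-P_L)*u$, so \eqref{eq:k1} gives
$$
\|v_L\|_{W^{1,q_0}(Q)}\lesssim\cN .
$$
On the other hand, \eqref{eq:k3} and H\"older's inequality give
$$
\|v_L\|_{W^{1,s}(Q)}\lesssim L^{1-\frac{\nu+1}2(\frac1r-\frac1s)}\,\|V\|_{L^p(\widetilde Q)}\,(L^{1/2}\cN)^{1-\tau}\,\|u\|_{L^q(\widetilde Q)}^\tau .
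$$
Interpolating and collecting the powers of $L$, we obtain
$$
\|v_L\|_{W^{1,q}(Q)}\lesssim L^{-e}\,\cN^{1-\theta\tau}\,\|V\|_{L^p(\widetilde Q)}^\theta\,\|u\|_{L^q(\widetilde Q)}^{\theta\tau},\qquad
e=\theta\left(\frac{q(\nu-1)}{4p}-1\right)>0 .
$$
Since $q\theta/p+\theta\tau=1$, the $q$-th powers can be summed over a grid of cubes by H\"older's inequality. Thus
\begin{equation}\label{eq:scatq}
\sum_{L\geq2}\|v_L\|_{W^{1,q}}\lesssim\cN^{1-\theta\tau}\|u\|_q^{\theta\tau}.
\end{equation}
For $L=1$ we cut $V$ at a large radius $R$. Young's and Sobolev's inequalities give
$$
\|G_1*(Vu)\|_q\lesssim\|V\|_{L^p(|x|>R)}\|u\|_q+R^{1/2}\cN .
$$
As $\|u\|_q$ is finite and $\theta\tau<1$, the last three displays imply $\|u\|_q\lesssim\cN$. Then also $\|G_1*(Vu)\|_{W^{1,q}}\lesssim\|u\|_q\lesssim\cN$, and \eqref{eq:freeq} and \eqref{eq:scatq} finish the proof.
\end{proof}

\section{Bounds for $0<\kappa<1/\nu$}

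\subsection{Resolvent bounds}

Here is the main result.

\begin{theorem}\label{main}
Let $\nu\geq2$ and $p=(\nu+1)/2+\kappa$ with $0<\kappa<1/\nu$, and let $V\in L^p\cap L^\infty$ be real. Then $\dim\Sigma(V)\leq\beta_0$, with $\beta_0$ as in \eqref{eq:beta}.

More precisely, for each $\beta\in(\beta_0,1)$ there is a Borel set $Z$ of zero $\beta$-dimensional Hausdorff measure such that, for every $\lambda\in\R$, each point of $\Sigma(\lambda V)\setminus Z$ is an eigenvalue of $-\Delta+\lambda V$.
\end{theorem}

The first assertion follows from the second, because there are only countably many eigenvalues.

\begin{corollary}\label{sing}
Under the same assumptions, the singular part of $H$ in $(0,\infty)$ is carried by a set of Hausdorff dimension at most $\beta_0$. If in addition $V\geq0$, then $-\Delta+\lambda V$ has no singular continuous spectrum for almost every $\lambda\in\R$.
\end{corollary}

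\begin{proof}
The singular part of the spectral measure of $f$ is carried by the set of $E$ at which $|\langle f,(H-E-i\epsilon)^{-1}f\rangle|\to\infty$. For compactly supported $f$ this set contains no regular energy. This proves the first assertion.

Let $V\geq0$ and $H_\lambda=-\Delta+\lambda V$. The negative spectrum is discrete, so the singular continuous part of $H_\lambda$ is carried by the Lebesgue null set $Z$. Spectral averaging \cite[Section 4]{CH} states that $\int_I\|\one_M(H_\lambda)V^{1/2}\phi\|_2^2\,d\lambda\leq C_I|M|\,\|\phi\|_2^2$ for bounded intervals $I$ and Borel sets $M$. Hence $V^{1/2}\one_Z(H_\lambda)=0$ for almost every $\lambda$. For such $\lambda$, the operator $H_\lambda$ agrees with $-\Delta$ on the invariant subspace $\operatorname{ran}\one_Z(H_\lambda)$. This subspace is trivial, because $-\Delta$ is absolutely continuous.
\end{proof}

Theorem \ref{main} rests on a bound for the force \eqref{eq:force}. We may assume $V\not\equiv0$, and we split it as
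$$
V=\sum_{j\geq0}V_j,\qquad V_j=V\,\one_{\{2^{-j-1}<|V|/\|V\|_\infty\leq2^{-j}\}} .
$$
Then $|V_j|\lesssim2^{-j}$ and $|\{V_j\neq0\}|\lesssim2^{jp}$. A real vector field $b$ is called \emph{admissible} if for some $a\in\R^\nu$ we have $|\partial^mb(x)|\lesssim(1+|x-a|)^{-|m|}$ for $|m|\leq3$, with a fixed constant. We put
$$
F_j(\phi,w)=\int_{\R^\nu}V_j\dv(b\,\phi\,\overline w)\,dx .
$$

\begin{proposition}\label{force}
Let $\beta\in(\beta_0,1)$. There are $\eta>0$ and a Borel set $Z_J\subset J$ of zero $\beta$-dimensional Hausdorff measure with the following property. For $k\in J\setminus Z_J$ there is a $C_k$ such that
$$
|F_j(u,u)|\leq C_k\,2^{-\eta j}\cN^2
$$
for all $j$, all $0<\epsilon\leq1$, all admissible $b$ and all solutions of \eqref{eq:eq}. The set $Z_J$ does not change when $V$ is multiplied by a non-zero constant.
\end{proposition}

We first show how this implies the theorem.

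\subsection{Proof of Theorem \ref{main}}

Let $Z$ be the set of all $k^2$ with $k\in Z_J$ for one of the intervals $J=[1/n,n]$. We fix $k\in J\setminus Z_J$ and show that $k^2$ is regular or an eigenvalue of $H$. The same argument applies to $\lambda V$. Constants may now depend on $k$.

\medskip
\emph{Step 1. A Morawetz inequality.} Let $u$ solve \eqref{eq:eq}. Pair the equation with $Au=2b\cdot\nabla u+(\dv b)u$ and take real parts. This gives
\begin{equation}\label{eq:morawetz}
\begin{aligned}
2\re\int\sum_{m,n}\partial_mb_n\,\partial_mu\,\overline{\partial_nu}
={}&\frac12\int(\Delta\dv b)|u|^2-\int V\dv(b|u|^2)\\
&+\re\int(f+i\epsilon u)\overline{Au}.
\end{aligned}
\end{equation}
Pairing the equation with $u$ shows that $\epsilon\|u\|_{H^1}^2\lesssim\|f\|_{X_*}\|u\|_X$. So the last integral in \eqref{eq:morawetz} is $O(\|f\|_{X_*}\cN)$. Pairing the equation with $\varphi u$, for a real $\varphi\in C_c^\infty$, gives
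$$
k^2\int\varphi|u|^2=\int\varphi|\nabla u|^2+\int\left(\varphi V-\tfrac12\Delta\varphi\right)|u|^2-\re\int\varphi f\overline u .
$$

We use the following two choices of $b$ and $\varphi$, in which $0\leq\varphi\leq1$ and $|\Delta\varphi|\lesssim L^{-2}$.
\begin{enumerate}
\item[(i)] $b=\nabla(L^2+|x-a|^2)^{1/2}$ and $\varphi=\chi_L(x-a)$.
\item[(ii)] $a=0$ and $b=\psi(|x|/L)\,x/|x|$. Here $\psi$ is smooth, vanishes on $[0,2]$, equals $1$ on $[32,\infty)$ and has positive derivative in between. The function $\varphi$ is supported in $\{3L\leq|x|\leq16L\}$ and equals $1$ on $\{4L\leq|x|\leq8L\}$.
\end{enumerate}
In both cases $b$ is admissible and $|\Delta\dv b|\lesssim(L+|x-a|)^{-3}$. The matrix $(\partial_mb_n)$ is non-negative, and it is $\gtrsim1/L$ on $\supp\varphi$. The two identities therefore yield
\begin{equation}\label{eq:local}
\frac1L\int\varphi\left(|u|^2+|\nabla u|^2\right)\lesssim\cD(u)+\|f\|_{X_*}\cN ,
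\end{equation}
where
$$
\cD(u)=\left|\int V\dv(b|u|^2)\right|+\frac1L\int\varphi|V||u|^2+\int_{\supp b}\frac{|u|^2}{(L+|x-a|)^3}.
$$
Note that $\cD(u)$ depends only on the restriction of $u$ to $\supp b$.

Let $\delta>0$, and choose $j_0$ with $2^{-j_0}+\sum_{j>j_0}2^{-\eta j}\leq\delta$. The function $\sum_{j\leq j_0}V_j$ is bounded and integrable. Hence its $L^{(q/2)'}$ norm outside some ball $B_\delta$ centered at the origin is at most $\delta$. We use Proposition \ref{force} for $j>j_0$, and H\"older's inequality with Proposition \ref{strichartz} for $j\leq j_0$. The result is
\begin{equation}\label{eq:D}
\cD(u)\lesssim(\delta+L^{-2})\,\cN^2+\|u\|_{H^1(B_\delta)}^2 ,
\end{equation}
with a constant independent of $\delta$.

\medskip
\emph{Step 2. An a priori bound.} Apply \eqref{eq:local} and \eqref{eq:D} with the choice (i), for all $a$ and all $L\geq L_0$, and with $\delta=L_0^{-2}$. A ball of radius less than $L_0$ lies in one of radius $L_0$, so
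$$
\|u\|_X^2\lesssim L_0^{-1}\cN^2+L_0\|f\|_{X_*}\cN+L_0\|u\|_{H^1(B_\delta)}^2 .
$$
Fixing $L_0$ large, we find a ball $B_*$ such that all solutions of \eqref{eq:eq} satisfy
\begin{equation}\label{eq:apriori}
\|u\|_X\lesssim\|f\|_{X_*}+\|u\|_{H^1(B_*)} .
\end{equation}

\medskip
\emph{Step 3. Removing the last term.} We follow the scheme of Agmon \cite{Ag}. Suppose that $k^2$ is not regular. Then there are solutions $u_n$ of \eqref{eq:eq}, with data $\epsilon_n$ and $f_n$, such that $\|u_n\|_X=1$ and $\|f_n\|_{X_*}\to0$. Since $\epsilon_n\leq\epsilon_n\|u_n\|_2^2\leq\|f_n\|_{X_*}$, we have $\epsilon_n\to0$. The $u_n$ are bounded in $H^2_{\rm loc}$, so a subsequence converges in $H^1_{\rm loc}$ to a solution of $-\Delta u+Vu=k^2u$. By \eqref{eq:apriori}, $u\neq0$. It remains to show that $u\in L^2$.

Put $m(L)=L^{-1}\|u\|^2_{H^1(L<|x|<2L)}$. Given $\delta>0$, let $L$ be so large that $\{|x|\leq L\}$ contains $B_*$ and $B_\delta$. The function $\widetilde u_n=(1-\chi_L)u_n$ solves \eqref{eq:eq} with the right side
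$$
\widetilde f_n=(1-\chi_L)f_n+2\nabla\chi_L\cdot\nabla u_n+(\Delta\chi_L)u_n ,
$$
and $\limsup\|\widetilde f_n\|_{X_*}^2\lesssim m(L)$. As $\widetilde u_n$ vanishes on $B_*$, \eqref{eq:apriori} gives $\limsup\|\widetilde u_n\|_X^2\lesssim m(L)$.

Now take the choice (ii), for which $\cD(u_n)=\cD(\widetilde u_n)$. Apply \eqref{eq:local} to $u_n$ and \eqref{eq:D} to $\widetilde u_n$, and let $n\to\infty$. We obtain
$$
m(4L)\lesssim(\delta+L^{-2})\,m(L).
$$
For small $\delta$ this says that $m(4L)\leq m(L)/8$ for all large $L$. Hence $\sum_LL\,m(L)<\infty$. So $u\in L^2$, and $k^2$ is an eigenvalue. \qed

\subsection{Proof of Proposition \ref{force}}

Let $\mu$ denote any Borel measure on $J$ with
\begin{equation}\label{eq:frostman}
\mu(I)\leq|I|^\beta\qquad\text{for all intervals } I .
\end{equation}
By Frostman's lemma \cite[Theorem 8.8]{M}, a Borel set that is null for all such $\mu$ has zero $\beta$-dimensional Hausdorff measure. The next lemma is the only source of a gain from averaging over $k$. For $w\in H^2(\R^\nu)$ put
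$$
\|w\|_{\ell,k}=\|w\|_{H^1}+\ell\,\|(\Delta+k^2)w\|_2 .
$$

\begin{lemma}\label{sieve}
Let $h\in L^2(\R^\nu)$, and let $\Phi$ be a real Lipschitz function with $|\nabla\Phi|=1$ almost everywhere. Put
$$
\Gamma(k)=\sup\left\{\left|\int h\,\nabla\big(e^{ik\Phi}\,\overline w\big)\,dy\right|:\ \|w\|_{\ell,k}\leq1\right\}.
$$
Then $\int\Gamma^2\,d\mu\lesssim\ell^{-\beta}\|h\|_2^2$, with a constant independent of $h$, $\Phi$ and $\mu$.
\end{lemma}

\begin{proof}
Let $k_n\in J$ be finitely many points with mutual distances at least $1/\ell$. We claim that
\begin{equation}\label{eq:sieve}
\Big\|\nabla\sum_ne^{-ik_n\Phi}w_n\Big\|_2^2\lesssim\sum_n\|w_n\|_{\ell,k_n}^2 .
\end{equation}
We may assume $w_n\in C_c^\infty$. Put $U(t,y)=\sum_ne^{-ik_nt}w_n(y)$ and
$$
\mathcal E(s)=\int\left|\nabla U+U_t\nabla\Phi\right|^2(s+\Phi(y),y)\,dy .
$$
Then $\mathcal E(0)$ is the left side of \eqref{eq:sieve}. With $Y=2\re(\overline{U_t}\nabla U)$, the integrand equals $|U_t|^2+|\nabla U|^2+Y\cdot\nabla\Phi$. Its derivative with respect to $s$ is
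$$
\dv_y\big[Y(s+\Phi(y),y)\big]+2\re\overline{U_t}\,(U_{tt}-\Delta U).
$$
The divergence integrates to zero. Therefore
\begin{align*}
\mathcal E(0)&\leq\frac1\ell\int_0^\ell\mathcal E\,ds+\int_0^\ell|\mathcal E'|\,ds\\
&\lesssim\int\!\!\int_0^\ell\left(\ell^{-1}\left(|U_t|^2+|\nabla U|^2\right)+\ell\,|U_{tt}-\Delta U|^2\right)(s+\Phi(y),y)\,ds\,dy .
\end{align*}
Here $U_{tt}-\Delta U=-\sum_ne^{-ik_nt}(\Delta+k_n^2)w_n$. For each $y$ we apply the inequality $\int_0^\ell|\sum c_ne^{-ik_ns}|^2ds\lesssim\ell\sum|c_n|^2$, which holds for $1/\ell$-separated frequencies \cite{MV}. This proves \eqref{eq:sieve}.

By duality, \eqref{eq:sieve} implies $\sum_n\Gamma(k_n)^2\lesssim\|h\|_2^2$. Divide $J$ into consecutive intervals $I_n$ of length $1/\ell$, the last one possibly shorter. Treating even and odd $n$ separately, we get $\sum_n\sup_{I_n}\Gamma^2\lesssim\|h\|_2^2$. Since $\mu(I_n)\leq\ell^{-\beta}$, the lemma follows.
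\end{proof}

Put $\sigma=p(1-2/q)-1$. This number tends to $\kappa$ as $q\to4p/(\nu-1)$, and we take $q$ so close that $\sigma<1$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|V_jh\|_2\lesssim2^{-j(1-\sigma)/2}\|h\|_q,\qquad \|V_jh\|_1\lesssim2^{j(p-1+\sigma)/2}\|h\|_q ,
\end{equation}
and consequently
\begin{equation}\label{eq:trivial}
|F_j(\phi,w)|\lesssim\min\left\{2^{-j(1-\sigma)/2}\|\phi\|_{H^1},\ 2^{j(p-1+\sigma)/2}\|\phi\|_{W^{1,\infty}}\right\}\|w\|_{W^{1,q}} .
\end{equation}
We now bound the force on $V_j$ due to a wave emitted by $V_{j'}$ at distance about $L$.

\begin{lemma}\label{emitted}
If $q$ is close enough to $4p/(\nu-1)$, there are $\eta>0$ and a set $Z_J$ as in Proposition \ref{force} such that the following holds for each $k\in J\setminus Z_J$. Let $j,j'\geq0$ and $\Lambda=2^{(j+j')/2}$. If $K$ is an $L$-kernel, $b$ is admissible and $|g|\leq|V_{j'}|h$, then
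$$
|F_j(K*g,w)|\leq C_k\,(\Lambda L)^{-\eta}\left(\|h\|_X+\|h\|_q\right)[w]_L .
$$
\end{lemma}

\begin{proof}
We normalize $\|h\|_X+\|h\|_q=[w]_L=1$.

\medskip
\emph{Step 1. Short and long distances.} We have $\|K*g\|_{H^1}\lesssim L\|g\|_2$ and $\|K*g\|_{W^{1,\infty}}\lesssim L^{-(\nu-1)/2}\|g\|_1$. So \eqref{eq:holder} and \eqref{eq:trivial} give
$$
|F_j(K*g,w)|\lesssim\min\left\{\frac{L}{\Lambda^{1-\sigma}},\ \Big(\frac{\Lambda^{D}}{L}\Big)^{\frac{\nu-1}2}\right\},\qquad D=1+\frac{2(\sigma+\kappa)}{\nu-1}.
$$
For any $\eta_0>0$, this proves the assertion, for all $k$ and some $\eta>0$, unless
\begin{equation}\label{eq:range}
\Lambda^{1-\sigma-\eta_0}\leq L\leq\Lambda^{D+\eta_0}.
\end{equation}

\medskip
\emph{Step 2. A majorant that depends only on $k$.} Let $\cQ_\ell$ be the grid of cubes of side $\ell$, and let $Q^*$ be the cube concentric with $Q$ and three times as large. We decompose
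$$
b=\sum_{\ell\leq L}\sum_{Q\in\cQ_\ell}b_Q,\qquad \supp b_Q\subset Q^*,\qquad |\partial^mb_Q|\lesssim\ell^{-|m|}\quad(|m|\leq2),
$$
so that for each $\ell<L$ only $O(1)$ terms are non-zero. To do so, use cutoffs to split $b$ into parts supported where $1+|x-a|\sim\ell$, for $\ell<L$, and a part supported where $1+|x-a|\gtrsim L$. Then multiply each part by a smooth partition of unity adapted to $\cQ_\ell$ or $\cQ_L$, respectively.

For $Q\in\cQ_\ell$ and $x\in\R^\nu$, let $\Gamma_{Q,x}(k)$ be the function of Lemma \ref{sieve} for the length $\ell$, the $L^2$ function $V_j\one_{Q^*}$ and the phase $\Phi(y)=|y-x|$. It is a supremum of continuous functions of $(x,k)$, hence lower semicontinuous. Let $N_Q$ be the $2L$-neighborhood of $Q^*$, and put
$$
\Theta_Q(k)=\left(\int_{N_Q}V_{j'}(x)^2\,\Gamma_{Q,x}(k)^2\,dx\right)^{1/2}.
$$
With $K(x)=e^{ik|x|}\alpha(x)$, the contribution of $b_Q$ to $F_j(K*g,w)$ is
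$$
\int_{N_Q}g(x)\int V_j(y)\dv_y\left(e^{ik|y-x|}\,\alpha(y-x)\,b_Q(y)\,\overline{w(y)}\right)dy\,dx .
$$
The factor $\alpha(\cdot-x)b_Q$ is supported in $Q^*$, has size $L^{-(\nu-1)/2}$ and is smooth on the scale $\ell$. Since $[w]_L=1$ and $\ell\leq L$, each component of $\overline{\alpha(\cdot-x)}\,b_Q\,w$ has $\|\cdot\|_{\ell,k}$ norm $\lesssim L^{-(\nu-1)/2}\ell^{1/2}$. So the inner integral is $\lesssim L^{-(\nu-1)/2}\ell^{1/2}\,\Gamma_{Q,x}(k)$. By the Schwarz inequality and $\|h\|_{L^2(N_Q)}\lesssim L^{1/2}$, the contribution of $b_Q$ is $\lesssim L^{1-\nu/2}\ell^{1/2}\Theta_Q(k)$. Summing, we find $|F_j(K*g,w)|\lesssim\Theta_{j,j',L}(k)$, where
$$
\Theta_{j,j',L}=L^{1-\nu/2}\Bigg(L^{1/2}\sum_{Q\in\cQ_L}\Theta_Q+\sum_{\ell<L}\ell^{1/2}\Big(\sum_{Q\in\cQ_\ell}\Theta_Q^2\Big)^{1/2}\Bigg).
$$
This function does not depend on $b$, $K$, $g$ or $w$.

\medskip
\emph{Step 3. Averaging.} By Lemma \ref{sieve}, for $Q\in\cQ_\ell$,
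$$
\|\Theta_Q\|_{L^2(\mu)}\lesssim\ell^{-\beta/2}\,\|V_{j'}\|_{L^2(N_Q)}\,\|V_j\|_{L^2(Q^*)} .
$$
The cubes $Q^*$ of a given size have bounded overlap, and so do the sets $N_Q$ with $Q\in\cQ_L$. Since $\beta<1$, the sum over $\ell$ is dominated by its largest term. We obtain
\begin{equation}\label{eq:average}
\|\Theta_{j,j',L}\|_{L^2(\mu)}\lesssim L^{(3-\nu-\beta)/2}\,\|V_j\|_2\|V_{j'}\|_2\lesssim L^{(3-\nu-\beta)/2}\Lambda^{p-2}.
\end{equation}
In the range \eqref{eq:range} the right side is largest at the lower end if $\nu\geq3$, and at the upper end if $\nu=2$. In the limit $\sigma\to\kappa$, $\eta_0\to0$ it is there equal to $\Lambda$ raised to the power
$$
\frac{(\nu-1)\kappa-(1-\kappa)\beta}{2}\quad\text{if }\nu\geq3,\qquad
\frac{6\kappa-(1+4\kappa)\beta}{2}\quad\text{if }\nu=2 .
$$
This power is negative precisely because $\beta>\beta_0$. We can therefore fix $q$ and $\eta_0$ so that the right side of \eqref{eq:average} is at most $\Lambda^{-2\eta_0}$ throughout \eqref{eq:range}.

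Let $Z_J$ be the set of $k\in J$ for which
$$
\sum\Lambda^{\eta_0}\,\Theta_{j,j',L}(k)=\infty ,
$$
the sum being over all $j,j',L$ that satisfy \eqref{eq:range}. For given $j,j'$ there are $O(1+j+j')$ such $L$. So the sum belongs to $L^2(\mu)$, and $\mu(Z_J)=0$ for every $\mu$ as in \eqref{eq:frostman}. The set $Z_J$ is Borel. It does not change when $V$ is replaced by $\lambda V$, since $\Theta_{j,j',L}$ is then multiplied by $\lambda^2$. For $k\notin Z_J$ we have $\Theta_{j,j',L}(k)\leq C_k\Lambda^{-\eta_0}$ in the range \eqref{eq:range}. There $L$ is at most a fixed power of $\Lambda$, and the lemma follows.
\end{proof}

It remains to reassemble $u$ and to treat the wave emitted by $f$.

\begin{proof}[Proof of Proposition \ref{force}]
Fix $k\in J\setminus Z_J$, and decrease $\eta$ so that $\eta\leq1-\sigma$. Put $u^{(1/2)}=u$ and $w_L=u^{(L/2)}+u^{(L)}$. By Proposition \ref{strichartz}, $\|w_1\|_{W^{1,q}}\lesssim\cN$ and $[w_L]_L\lesssim\cN$ for $L\geq2$. Since $|u^{(L/2)}|^2-|u^{(L)}|^2=\re(u_L\overline{w_L})$, we have
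$$
F_j(u,u)=\re\sum_LF_j(G_L*f,w_L)-\re\sum_L\sum_{j'}F_j\big(G_L*(V_{j'}u),w_L\big).
$$
In the double sum we use Lemma \ref{emitted} with $h=|u|$ for $L\geq2$, and \eqref{eq:holder} and \eqref{eq:trivial} for $L=1$. This bounds it by a constant times
$$
\sum_L\sum_{j'}\big(2^{(j+j')/2}L\big)^{-\eta}\cN^2\lesssim2^{-\eta j/2}\cN^2 .
$$

In the first sum we regard the $w_L$ as fixed and decompose $f$ into atoms. It suffices to prove, for every atom $f_0$, that
\begin{equation}\label{eq:atom}
\sum_L|F_j(G_L*f_0,w_L)|\lesssim(1+j)\,2^{-\eta j/2}\cN .
\end{equation}
The term $L=1$ is covered by \eqref{eq:trivial}. For $L\geq2$ we use a $TT^*$ argument. Write $w=w_L$. Then $F_j(\phi,w)=\int\phi\,\overline S$, where
$$
S=V_j\dv(bw)-\dv(V_jbw)=g_0+\sum_m\partial_mg_m ,
$$
and $|g_m|\lesssim|V_j|(|w|+|\nabla w|)$ for $m=0,\ldots,\nu$. Let $z'=k^2+i/L$ and $\psi=(-\Delta-z')^{-1}S\in H^1$. Taking the imaginary part of $\int\psi\,\overline S$, we get
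$$
\|\psi\|_2^2\leq L\,|F_j(\psi,w)| .
$$
Let $G'_{L'}$ be the pieces of the Green's function at $z'$. For $L'\geq2$,
$$
G'_{L'}*S=G'_{L'}*g_0+\sum_m(\partial_mG'_{L'})*g_m .
$$
By Lemma \ref{kernels}, $\max\{1,L'/L\}\,G'_{L'}$ is an $L'$-kernel, while $[w]_{L'}\leq\max\{1,L'/L\}[w]_L$. So Lemma \ref{emitted}, with $j'=j$, gives
$$
|F_j(G'_{L'}*S,w)|\lesssim(2^jL')^{-\eta}\cN^2 .
$$
For $L'=1$ the same bound follows from \eqref{eq:holder}, \eqref{eq:trivial} and $\|G_1'*S\|_{H^1}\lesssim\|S\|_{H^{-1}}$. Summing over $L'$, we obtain $\|\psi\|_2^2\lesssim L\,2^{-\eta j}\cN^2$.

Next, $L(-\Delta-\overline{z'})G_L$ is an $L$-kernel. By \eqref{eq:k1},
$$
|F_j(G_L*f_0,w)|\leq\|(-\Delta-\overline{z'})G_L*f_0\|_2\,\|\psi\|_2\lesssim L^{-1/2}\|\psi\|_2\lesssim2^{-\eta j/2}\cN .
$$
Finally, if $f_0$ has radius $\rho$, then \eqref{eq:k4} and \eqref{eq:trivial} give
$$
|F_j(G_L*f_0,w)|\lesssim2^{jp}\min\{L/\rho,\rho/L\}^{1/2}\cN .
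$$
We use the former bound for the $O(1+j)$ values of $L$ with $|\log_2(L/\rho)|\leq2(p+1)j$, and the latter for the rest. This proves \eqref{eq:atom}, and with it the proposition, with $\eta/3$ in place of $\eta$.
\end{proof}

\appendix

\section{Bounds on the free Green's function}

\begin{proof}[Proof of Lemma \ref{kernels}]
Let $\zeta=\sqrt z$ with $\im\zeta>0$. Then $|\zeta-k|\lesssim\epsilon\lesssim\im\zeta$ and
$$
G(x)=\frac i4\left(\frac{\zeta}{2\pi|x|}\right)^{\frac{\nu-2}2}H^{(1)}_{\frac{\nu-2}2}(\zeta|x|).
$$
By the asymptotic expansion of the Hankel function, which may be differentiated, we have $G=e^{ik|x|}\alpha$ for $|x|\geq1/2$, where
$$
|\partial^m\alpha(x)|\lesssim_m|x|^{-\frac{\nu-1}2-|m|}e^{-2c\epsilon|x|}.
$$
This proves the assertions about $G_L$ and $P_L$. Near the origin $|\nabla G|\lesssim|x|^{1-\nu}$ and $|G|\lesssim|x|^{2-\nu}$, with a logarithm if $\nu=2$. Since $p>\nu/2$, this gives the bounds on $G_1$ in $L^{p'}$ and $W^{1,1}$. The bound on $\widehat{G_1}$ follows from these and from $(|\xi|^2-z)\widehat{G_1}=1-\widehat{P_1}$.

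Every $L$-kernel satisfies, for each $N$,
\begin{equation}\label{eq:symbol}
|\widehat K(\xi)|\lesssim_NM(|\xi|),\qquad M(t)=L\,(1+L|t-k|)^{-N}.
\end{equation}
If $|\xi|\notin[k/2,2k]$, this follows by repeated integration by parts, since the phase $k|x|-x\cdot\xi$ has no critical point. Otherwise we use polar coordinates $x=\varrho\omega$. Stationary phase shows that the integral over $\omega$ equals $\sum_\pm e^{\pm i\varrho|\xi|}c_\pm(\varrho,\xi)$ with $|\partial_\varrho^mc_\pm|\lesssim L^{1-\nu-m}$. Integration by parts in $\varrho$ then gives \eqref{eq:symbol}.

Let $\mathbb S_t$ be the sphere of radius $t$. The Agmon--H\"ormander trace inequality \cite{AH} and the Stein--Tomas theorem \cite[Chapter IX]{St} give, after scaling,
$$
\|\widehat{\phi\,d\sigma}\|_X\lesssim\|\phi\|_{L^2(\mathbb S_t)},\qquad
\|\widehat{\phi\,d\sigma}\|_{q_0}\lesssim(1+t)\|\phi\|_{L^2(\mathbb S_t)} .
$$
The dual of the first bound is $\|\widehat f\|_{L^2(\mathbb S_t)}\lesssim\|f\|_{X_*}$. Writing the inverse Fourier transform in polar coordinates, we get
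\begin{align*}
\|K*f\|_X+\|K*f\|_{q_0}&\lesssim\int_0^\infty(1+t)M(t)\|\widehat f\|_{L^2(\mathbb S_t)}\,dt,\\
\|K*f\|_2^2&\lesssim\int_0^\infty M(t)^2\|\widehat f\|^2_{L^2(\mathbb S_t)}\,dt .
\end{align*}
The Schwarz inequality and the dual trace bound now yield \eqref{eq:k1}.

On a ball of radius $\rho$, the function $K*f$ depends only on the values of $f$ in the concentric ball of radius $\rho+2L$. So \eqref{eq:k2} follows from the $X$ bound in \eqref{eq:k1} if $\rho\leq L$, and from the $L^2$ bound if $\rho\geq L$.

The inequality in \eqref{eq:k3} is trivial for $(r,s)=(1,\infty)$. It is contained in \eqref{eq:k1} for $(2,2)$ and $(2,q_0)$, and it follows by duality for $(q_0',2)$. The Riesz--Thorin theorem gives the stated range.

Finally, for an atom of radius $\rho$ we have $\|K\|_2\|f\|_2\lesssim(L/\rho)^{1/2}$ and $\|K\|_\infty\|f\|_1\lesssim(\rho/L)^{(\nu-1)/2}$. This proves \eqref{eq:k4}.
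\end{proof}

\end{document}
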